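\documentclass[12pt]{amsart}
\usepackage[colorlinks=true]{hyperref}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{a4wide}

\title[Persistent fractal singular sets]{Fractal singular sets of minimizing harmonic maps\\ that cannot be perturbed away}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\n}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
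\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that generic regularity fails for minimizing harmonic maps into smooth targets in every dimension $n\ge4$. Given any compact set $K\subset\R^{n-3}$, we construct a smooth metric on $\Sp^n$ and a nonempty open set of boundary maps on an $n$-dimensional domain such that:
\begin{enumerate}
\item the singular set of every minimizer is the image of $K$ under a bi-Lipschitz homeomorphism close to the identity;
\item this remains true after any small perturbation of the metric of the domain.
\end{enumerate}
In particular, Cantor sets of every dimension $s\in(0,n-3]$ occur as singular sets which no small change of the boundary map or of the domain metric can remove or simplify.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^n$ be a bounded smooth domain and $\n$ a closed smooth submanifold of a Euclidean space. This paper concerns the singular set $\sing u$ of maps which minimize
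\[
\int_\Omega|\nabla u|^2\,dx\quad\text{in the class of $u\in W^{1,2}(\Omega,\n)$ with a given trace.}
\]
This set has dimension at most $n-3$ by Schoen and Uhlenbeck \cite{SU1}. It is rectifiable, with locally finite $\cH^{n-3}$-measure, by Naber and Valtorta \cite{NV}. For $\n=\Sp^2$ two theorems describe its dependence on the boundary map. The first is due to Hardt and Lin.

\begin{theorem}[\cite{HL89}]\label{th:HL}
Let $n=3$ and let $\vp\colon\partial\Omega\to\Sp^2$ be a Lipschitz map with only one minimizer $u$. If $\psi$ is close enough to $\vp$ in the Lipschitz norm, then every minimizer with trace $\psi$ has as many singular points as $u$. The two singular sets are matched by a bi-Lipschitz homeomorphism of $\Omega$ close to the identity.
\end{theorem}

The second is due to Mazowiecka, Mi\'skiewicz and Schikorra.

\begin{theorem}[{\cite[Theorem 1.3]{MMS}}]\label{th:MMS}
Let $n\ge3$ and let $\vp\in W^{1,n-1}(\partial\Omega,\Sp^2)$ have only one minimizer $u$. If $u_i$ are minimizers whose traces tend to $\vp$ in $W^{1,n-1}$, then $\cH^{n-3}\llcorner\sing u_i$ tends to $\cH^{n-3}\llcorner\sing u$ in the Wasserstein distance.
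\end{theorem}

The stable objects in these theorems are simple. They are finite sets for $n=3$, and H\"older submanifolds up to a set of lower dimension for $n\ge4$ \cite{HL90,Mis}. One cannot expect such a description for every variational problem with smooth coefficients. Simon \cite{Si23} prescribed arbitrary closed subsets of a plane as singular sets of stable minimal hypersurfaces. Liu \cite{Liu1} found area minimizing currents with fractal singular sets, and Jiang, Li and Yu \cite{JLY} prescribed singular sets of stationary, not necessarily minimizing, harmonic maps.

The natural hope is that such behavior is accidental, and that the singular set is simple for \emph{generic} data. For area minimizing hypersurfaces a generic choice of the boundary removes all singularities up to ambient dimension $11$ \cite{HS,CMS,CMSW}. For harmonic maps, the question of what generic boundary data imply about singularities is posed as a longstanding problem by Li \cite{Li}. He answers it for analytic targets in the first dimension in which singularities occur, where they are isolated: generically the links of their tangent maps have the least possible Morse index.

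Our main result is that for smooth targets and $n\ge4$ there is no generic structure theorem. Every compact subset of an $(n-3)$-plane is as stable as the finite sets of Theorem~\ref{th:HL}. We write $\gamma_0$ for the Euclidean metric. A \emph{$\gamma$-minimizer} is a minimizer of the Dirichlet energy computed with a metric $\gamma$ on the domain.

\begin{theorem}\label{th:main}
Let $n\ge4$, let $\Omega\subset\R^n$ be a bounded smooth domain, let $K\subset\Omega\cap(\{0\}\times\R^{n-3})$ be a nonempty compact set, and let $\eps\in(0,1)$. There are a smooth closed hypersurface $\n\subset\R^{n+1}$ diffeomorphic to $\Sp^n$, a map $\vp_*\in C^\infty(\partial\Omega,\n)$ and a number $\delta_*>0$ with the following property.

Let $\vp\colon\partial\Omega\to\n$ be a smooth map and $\gamma$ a smooth metric on $\overline\Omega$ with
\[
\|\vp-\vp_*\|_{C^3}+\|\gamma-\gamma_0\|_{C^3}<\delta_* .
\]
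Then every $\gamma$-minimizer $u\in W^{1,2}(\Omega,\n)$ with trace $\vp$ satisfies
\[
\sing u=H(K),
\]
where $H$ is a bi-Lipschitz homeomorphism of $\R^n$, equal to the identity outside $\Omega$, with $\sup|H-\id|+\Lip(H-\id)\le\eps$.
\end{theorem}

Particular choices of $K$ give the following. The last item uses the Menger--N\"obeling embedding theorem.

\begin{corollary}
Let $n\ge4$. Each of the following holds, for a suitable smooth metric on $\Sp^n$, for all minimizers $B^n\to\Sp^n$ whose traces lie in a suitable nonempty open subset of $C^\infty(\partial B^n,\Sp^n)$.
\begin{enumerate}
\item The singular set is a Cantor set with $0<\cH^s(\sing u)<\infty$, for any prescribed $s\in(0,n-3]$.
\item The singular set is countably infinite.
\item The singular set is homeomorphic to any prescribed nonempty compact metric space of topological dimension at most $(n-4)/2$.
\end{enumerate}
\end{corollary}

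The restrictions $n\ge4$ and $s\le n-3$ are necessary by \cite{SU1}. The singularities are not forced by the topology of the target, since every boundary map into $\Sp^n$ has a smooth extension. Nor is their arrangement visible in the tangent maps. We shall see that each singular point has a unique tangent map, which up to isometries is
\begin{equation}\label{eq:Psi}
\Psi(x',y)=\frac{x'}{|x'|},\qquad (x',y)\in\R^3\times\R^{n-3},
\end{equation}
with values in a totally geodesic two-sphere of $\n$.

The closest earlier result is that of White \cite{Wh}. He found a smooth target and an open set of boundary maps for which minimizers have an isolated singularity with a continuum of tangent maps. The idea of letting a family of spheres of varying size drive a slow motion across the scales comes from that paper. For area minimizing currents of higher codimension, singularities that survive perturbations of the metric were found by Liu \cite{Liu2}.

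Our target depends on $K$ and is not real analytic, and Theorem~\ref{th:main} does not allow it to be perturbed. Whether singular sets can be fractal for analytic targets, or for generic ones, is not decided here.

The target contains a family of round two-spheres, parametrized by a variable $z$, of radius $\sqrt{1-G(z)}$. The function $G\ge0$ vanishes on a cone $\cC$ over $K$ and has no other critical points. We study minimizers $u=(p,z)$ for which the spherical component $p$ is close to $\Psi$, while $z$ crosses $\cC$ transversally along the axis of $\Psi$. As one zooms in, $z$ is pushed in the direction of $\nabla G$. Off $\cC$ it eventually reaches the region where the spheres collapse, and the singularity disappears. On $\cC$ it stays. We never need to describe the very small scales at which the singularities disappear.

The proof has two parts. In Section~\ref{s:z} we show that $z$ takes the singular set onto a section of $\cC$, and that on this set it is close to an affine map in the Lipschitz norm. In Section~\ref{s:p} we show that the singular set is a Lipschitz graph. That part follows the blow-up scheme of Simon \cite{Si93}. His scheme needs a singular set without gaps, and ours may have gaps at every scale. We use instead a quantitative form of Lin's null Lagrangian inequality \cite{Lin}, Lemma~\ref{la:slice}.

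\textbf{Notation.}
Points of the domain are written $x=(x',y)\in\R^3\times\R^{n-3}$, and $K$ is also regarded as a subset of $\R^{n-3}$. The partial gradients are $\nabla'$ and $\nabla_y$. For a ball $B$, the concentric ball of half the radius is $\frac12B$, and $v_B=\fint_Bv$ is the mean of $v$. All metrics on the domain are smooth and close to $\gamma_0$ in $C^3$. The target will depend on a large parameter $\Lambda$. The positive constants $C$ and $c_0$ may change from line to line, and \emph{never depend on $\Lambda$}.

\section{The target manifold}

We write points of $\R^{n+1}$ as $(p,z)\in\R^3\times\R^{n-2}$, and $z=(\bar z,z_*)\in\R^{n-3}\times\R$. Let
\[
\cC=\{t(\kappa,1):\kappa\in K,\ 0\le t\le2\},\qquad d(z)=\dist(z,\cC).
\]
Fix a smooth function $\chi\ge0$ on $\R^{n-2}$ whose zero set is $\cC$, all of whose derivatives vanish on $\cC$, and which equals $|z|^2$ outside a large ball. Put
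\[
f(z)=\int_0^1\chi(tz)\,\frac{dt}t .
\]
Then $f\ge0$ is smooth and $z\cdot\nabla f=\chi$. Since $\cC$ is star-shaped, $f$ vanishes on $\cC$ with all its derivatives. For large $|z|$ it is the sum of $\frac12|z|^2$ and a smooth function of $z/|z|$. So its derivatives of each order $\ge2$ are bounded.

Fix also a smooth convex function $g$ on $\R$ with $g(t)=0$ for $t\le0$ and $0<g(t)\le t^2$ for $t>0$. For large $\Lambda$ we define
\[
G(z)=\Lambda^{-3}f(z)+g(|z|-\Lambda),\qquad
\n=\n_\Lambda=\{(p,z):|p|^2+G(z)=1\}.
\]
We have
\begin{equation}\label{eq:radial}
z\cdot\nabla G=\Lambda^{-3}\chi(z)+|z|\,g'(|z|-\Lambda).
\end{equation}
Hence the critical set of $G$ is exactly $\cC$. Moreover, every ray from the origin meets $\n$ once and transversally, so $\n$ is diffeomorphic to $\Sp^n$.

\begin{lemma}\label{la:target}
For large $\Lambda$, the derivatives of $G$ of each order are bounded on $\n$ independently of $\Lambda$, and at points $(p,z)\in\n$
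\begin{gather}
|p|^2+|\nabla G|^2\ge c_0,\qquad \nabla^2G\ge-C\Lambda^{-3},\label{eq:G1}\\
G+|\nabla G|\le C\Lambda^{-1}\min\{d(z),d(z)^2\},\label{eq:G2}\\
c_0\Lambda|\nabla G|^2\le\nabla f\cdot\nabla G\le C\Lambda.\label{eq:G3}
\end{gather}
\end{lemma}

\begin{proof}
Where $G\le1$ we have $|z|\le\Lambda+C$. This gives the bounds on the derivatives, and also $\Lambda^{-3}f\le\frac12$. If $|p|^2\le\frac14$, then $g\ge\frac14$, so $|\nabla G|\ge g'\ge c_0$ by \eqref{eq:radial}. The function $g(|z|-\Lambda)$ is convex. This proves \eqref{eq:G1}.

By Taylor's formula $f\le Cd^2$ and $|\nabla f|\le C\min\{d,d^2\}$. Also $d\le2\Lambda$ on $\n$, and $d\ge\Lambda/2$ where $g\ne0$. This proves \eqref{eq:G2}. Finally, $\chi=|z|^2$ where $g'\neq0$, so
\[
\nabla f\cdot\nabla G=\Lambda^{-3}|\nabla f|^2+|z|g',\qquad
|\nabla G|^2\le2\Lambda^{-6}|\nabla f|^2+2(g')^2 .
\]
Since $0\le g'\le C$ on $\n$, we obtain \eqref{eq:G3}.
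\end{proof}

A $\gamma$-minimizer $u=(p,z)$ into $\n$ is a weak solution of
\begin{equation}\label{eq:EL}
\Delta_\gamma p=-\lambda p,\qquad\Delta_\gamma z=-\frac\lambda2\nabla G(z),\qquad
\lambda=\frac{|\nabla p|_\gamma^2+\frac12\gamma^{ij}\nabla^2G(\partial_iz,\partial_jz)}{|p|^2+\frac14|\nabla G|^2}.
\end{equation}
By Lemma~\ref{la:target},
\begin{equation}\label{eq:lambda}
-C\Lambda^{-3}|\nabla z|^2\le\lambda\le C|\nabla u|^2 .
\end{equation}
As $\Lambda\to\infty$, the manifolds $\n_\Lambda$ converge locally to $\Sp^2\times\R^{n-2}$. Our minimizers will be close to the following map into this limit:
\[
u_0=(\Psi,z_0),\qquad z_0(x',y)=(y,1).
\]

\section{Uniform estimates for minimizers}

The results of this section are standard for a fixed target. We need them with constants independent of $\Lambda$. The first one is proved by the projection method of Hardt, Kinderlehrer and Lin \cite{HKL,HL87}.

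\begin{lemma}[Extension property]\label{la:ext}
Let $B$ be a ball and let $v\in W^{1,2}(B,\R^{n+1})$ have its trace in $\n$. There is $\tilde v\in W^{1,2}(B,\n)$ with the same trace and $\|\nabla\tilde v\|_{L^2}\le C\|\nabla v\|_{L^2}$.
\end{lemma}

\begin{proof}
Let $\pi$ be the nearest point projection onto the disc $D=\{p=0,\ |z|\le\Lambda\}$. For $\xi\notin D$ put $\nu=(\xi-\pi(\xi))/|\xi-\pi(\xi)|$, and consider $F=|p|^2+G(z)$ on the half-line $\pi(\xi)+s\nu$, $s\geq0$. With $t=(|z|-\Lambda)_+$ we have there
\[
|p|^2+t^2=s^2,\qquad s\,\partial_sF\ge2|p|^2+tg'(t)\ge|p|^2+g(t).
\]
Recall that $\Lambda^{-3}f\le\frac12$ on $D$ and wherever $F\le1$. So the half-line meets $\n$ at exactly one point $P(\xi)$, and at this point $2^{-1/2}\le s\le C$ and $\partial_sF\ge c_0$. Thus $P$ is a locally Lipschitz retraction of $\R^{n+1}\setminus D$ onto $\n$, with $|\nabla P|\le C(1+\dist(\cdot,D)^{-1})$.

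Let $\beta$ be a cutoff function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For $a\in\R^3$ with $|a|<\frac18$ put
\[
P_a(\xi)=P\big(\xi-\beta(\dist(\xi,D))\,(a,0)\big).
\]
Then $P_a=\id$ on $\n$ and $|\nabla P_a(p,z)|\le C(1+|p-a|^{-1})$. Since $|a|^{-2}$ is locally integrable in $\R^3$, Fubini's theorem shows that $\tilde v=P_a\circ v$ has the required properties for some $a$.
\end{proof}

\begin{proposition}\label{pr:uniform}
There are $q\in(2,3)$ and $\eps_1>0$, independent of $\Lambda$, such that every $\gamma$-minimizer $u\colon B\to\n$ on a ball of radius $r\le1$ satisfies
\begin{equation}\label{eq:cacc}
\fint_{\frac12B}|\nabla u|^2\le\frac C{r^2}\fint_B|u-u_B|^2,\qquad
\Big(\fint_{\frac12B}|\nabla u|^q\Big)^{2/q}\le C\fint_B|\nabla u|^2 .
\end{equation}
If $\fint_B|u-u_B|^2\le\eps_1$, then $u$ is smooth in $\frac12B$, and $r|\nabla u|+r^2|\nabla^2u|\le C$ there.
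\end{proposition}

\begin{proof}
For concentric balls $B_s\subset B_t\subset B$, apply Lemma~\ref{la:ext} to $u-\zeta(u-u_B)$, where $\zeta$ is a cutoff function between them. Minimality gives
\[
\int_{B_s}|\nabla u|^2\le C\int_{B_t\setminus B_s}|\nabla u|^2+\frac C{(t-s)^2}\int_B|u-u_B|^2 .
\]
Hole filling yields the first inequality in \eqref{eq:cacc}, and Gehring's lemma yields the second, see \cite[Chapter V]{Gia}.

By \eqref{eq:EL} and \eqref{eq:lambda} we have $|\Delta_\gamma u|\le C|\nabla u|^2$. This bound and the Caccioppoli inequality are all that is used to obtain H\"older continuity from small mean oscillation by harmonic approximation. The higher estimates use only bounds for the coefficients of \eqref{eq:EL} and their derivatives, which are uniform by Lemma~\ref{la:target}. See \cite[Chapters 1 and 2]{Si96}.
\end{proof}

\begin{corollary}[Hardy inequality]\label{co:hardy}
Let $u\colon\Omega\to\n$ be a $\gamma$-minimizer with energy at most $E$, and let $B\subset\Omega$ be a ball with $\dist(B,\partial\Omega)\ge r_0>0$. Then
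\begin{equation}\label{eq:hardy}
\int_B|\nabla u|^2\zeta^2\le C(E,r_0)\int_B|\nabla\zeta|^2\qquad\text{for all }\zeta\in W^{1,2}_0(B).
\end{equation}
\end{corollary}

\begin{proof}
By the monotonicity formula and \eqref{eq:cacc}, the function $V=|\nabla u|^2\mathbf 1_B$ satisfies $r^2(\fint_{B_r(x)}V^{q/2})^{2/q}\le C$ on all balls. As $1<q/2\le n/2$, this is the hypothesis of the Fefferman--Phong inequality $\int V\zeta^2\le C\int|\nabla\zeta|^2$, see \cite{Fef,CF}.
\end{proof}

\section{The slow component}\label{s:z}

Fix an open set $U$ with $K\subset U\Subset\Omega$, and $r_0\in(0,1)$ such that $\dist(K,\partial U)$ and $\dist(U,\partial\Omega)$ are at least $4r_0$. In this section $u=(p,z)\colon\Omega\to\n_\Lambda$ is a $\gamma$-minimizer with
\begin{equation}\label{eq:close}
\|u-u_0\|_{W^{1,2}(\Omega)}+\|\gamma-\gamma_0\|_{C^3}+\Lambda^{-1}\le\delta,
\end{equation}
and $\delta$ is small. Constants may depend on $K$, $U$ and $\Omega$, but not on $\delta$. All balls have radius at most $r_0$ and lie within distance $2r_0$ of $U$, so \eqref{eq:hardy} applies to them. We put
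\[
\mu=|\lambda|\,|\nabla G(z)|^2,\qquad O(B)=\fint_B|\nabla z-(\nabla z)_B| .
\]

\begin{lemma}[Harmonic comparison]\label{la:comp}
There is $\theta=\theta(n)\in(0,\frac18]$ such that for $B=B_r(x)$ and $B'=B_{\theta r}(\tilde x)$ with $|\tilde x-x|\le r/4$,
\begin{align}
\fint_{B'}|\nabla z|^2&\le\frac{\theta^{-1/2}}2\fint_B|\nabla z|^2+C\fint_{\frac12B}\mu,\label{eq:comp1}\\
O(B')&\le\frac12O(B)+Cr\fint_{\frac12B}|\Delta_\gamma z|+C\delta r\fint_B|\nabla z|.\label{eq:comp2}
\end{align}
\end{lemma}

\begin{proof}
Let $h$ be $\gamma$-harmonic in $\frac12B$ with the trace of $z$. We have $|\Delta_\gamma z|\le C|\nabla u|\,\mu^{1/2}$. Testing the equation with $z-h$ and using \eqref{eq:hardy} gives the first of the estimates
\[
\int_{\frac12B}|\nabla(z-h)|^2\le C\int_{\frac12B}\mu,\qquad
\int_{\frac12B}|\nabla(z-h)|\le Cr\int_{\frac12B}|\Delta_\gamma z| .
\]
The second follows from the gradient bound for the Green function. For any $\theta\le\frac18$ and $L=(\nabla z)_B$, interior estimates give
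\[
\sup_{B'}|\nabla h|^2\le C(n)\fint_B|\nabla z|^2,\qquad
r\sup_{B'}|\nabla^2h|\le C(n)\Big(\fint_{\frac12B}|\nabla h-L|+\delta r|L|\Big).
\]
So \eqref{eq:comp1} and \eqref{eq:comp2} hold with the leading coefficients $C(n)$ and $C(n)\theta$, the other constants depending on $\theta$. It remains to fix $\theta$ small.
\end{proof}

From now on $r_i=\theta^ir_0$.

\subsection{Behavior at a singular point}
The set $\cC$ repels the slow motion of $z$. Hence $z$ can converge to $\cC$ only if it is close to $\cC$ at all scales.

\begin{proposition}\label{pr:back}
There is a constant $M$, independent of $\delta$, such that for small $\delta$
\[
d\big(z_{B_{r_i}(x)}\big)^2\le Mr_i^{3/2}\qquad\text{for all }x\in U\cap\sing u\text{ and }i\ge0 .
\]
\end{proposition}

\begin{proof}
Write $B_i=B_{r_i}(x)$, $a_i=r_i^2\fint_{B_i}|\nabla z|^2$ and $m_i=r_i^2\fint_{B_i}\mu$. Let $\lambda_-$ be the negative part of $\lambda$. By \eqref{eq:EL}, \eqref{eq:G3} and \eqref{eq:lambda}, we have in the weak sense
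\begin{equation}\label{eq:lyap}
\Delta_\gamma\big(f(z)\big)\le\Big(-\frac{|\lambda|}2+\lambda_-\Big)\nabla f\cdot\nabla G+C|\nabla z|^2\le-c_0\Lambda\mu+C|\nabla z|^2 .
\end{equation}
For $l>i$ let $\Gamma$ solve $-\Delta_\gamma\Gamma=|B_l|^{-1}\mathbf 1_{B_l}$ in $B_i$, with $\Gamma=0$ on $\partial B_i$. The usual bounds for the Green function give
\[
c_0\sum_{s=i+1}^lr_s^{2-n}\mathbf 1_{B_s}\le\Gamma\le C\sum_{s=i}^lr_s^{2-n}\mathbf 1_{B_s}.
\]
We test \eqref{eq:lyap} with $\Gamma$. The boundary term has a sign because $f\ge0$, and we obtain
\[
\Lambda\sum_{s=i+1}^lm_s\le C\sum_{s=i}^la_s+C\fint_{B_l}f(z).
\]
By \eqref{eq:comp1}, $a_{s+1}\le\frac12\theta^{3/2}a_s+Cm_s$. If $\Lambda$ is large, it follows that
\begin{equation}\label{eq:sum}
\sum_{s=i+2}^{l+1}a_s\le\frac{\theta^{3/2}}2\sum_{s=i+1}^la_s+\frac{\theta^3}2\sum_{s=i}^la_s+C\fint_{B_l}f(z).
\end{equation}

The function $f(z)$ is bounded, so \eqref{eq:sum} shows first that $\sum a_s<\infty$. Therefore every tangent map of $u$ at $x$ has the form $(\tilde p,c)$ with a constant $c$. As $x$ is singular, $\tilde p$ is not constant \cite{SU1}. The equation \eqref{eq:EL} for the tangent map now forces $\nabla G(c)=0$, that is, $c\in\cC$. Consequently $\fint_{B_l}f(z)\to0$.

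Let $l\to\infty$ in \eqref{eq:sum}. The tails $A_i=\sum_{s\ge i}a_s$ satisfy
\[
A_{i+2}\le\tfrac12\theta^{3/2}A_{i+1}+\tfrac12\theta^3A_i .
\]
For $i=0$ this gives $A_0\le C(a_0+a_1)\le C$, and then $A_i\le Cr_i^{3/2}$ by induction. By Poincar\'e's inequality, $|z_{B_{i+1}}-z_{B_i}|\le Cr_i^{3/4}$. So the means $z_{B_i}$ converge at this rate, and we have seen that their limit lies in $\cC$.
\end{proof}

We fix $M$, so large that also $\fint_{B_{r_0}(x)}|\nabla z|^2\le M$ for all $x\in U$.

\subsection{Admissible points}

\begin{definition}
A \emph{chain} is a finite or infinite sequence of balls $B_i=B_{r_i}(x_i)$, $i\geq 0$, with $x_0\in U$ and $|x_{i+1}-x_i|\le r_i/4$. It is \emph{admissible} if $d(z_{B_i})^2\le Mr_i^{3/2}$ for all its members. A point is \emph{admissible} if it is the limit of the centers of an infinite admissible chain.
\end{definition}

By Proposition~\ref{pr:back}, all singular points in $U$ are admissible.

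\begin{lemma}\label{la:chain}
If $\delta$ is small, every ball $B_i$ of an admissible chain satisfies
\begin{equation}\label{eq:chain1}
\fint_{B_i}|\nabla z|^2\le Mr_i^{-1/2},\qquad\fint_{B_i}|\nabla(z-z_0)|\le C\delta .
\end{equation}
Moreover, for every ball $B'\subset B_i$ of radius $r_{i+1}$,
\begin{equation}\label{eq:chain2}
|(z-z_0)_{B'}-(z-z_0)_{B_i}|\le C\delta r_i,\qquad|(z-z_0)_{B'}|\le C\delta .
\end{equation}
\end{lemma}

\begin{proof}
Put $E_i=\fint_{B_i}|\nabla z|^2$ and let $c_i\in\cC$ be a point nearest to $z_{B_i}$. By \eqref{eq:G2},
\[
\mu+|\Delta_\gamma z|\le C\delta|\nabla u|^2|z-c_i|^2 .
\]
Apply \eqref{eq:hardy} to $z-c_i$ times a cutoff function, and use Poincar\'e's inequality. This gives
\[
\fint_{\frac12B_i}\big(\mu+|\Delta_\gamma z|\big)\le C\delta\big(E_i+Mr_i^{-1/2}\big).
\]
Now \eqref{eq:comp1} yields $E_i\le Mr_i^{-1/2}$ by induction, if $\delta$ is small. Then \eqref{eq:comp2} yields
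\[
O(B_{i+1})\le\tfrac12O(B_i)+C\delta r_i^{1/2}.
\]
The gradient $\nabla z_0$ is constant and $\fint_{B_0}|\nabla(z-z_0)|\le C\delta$. Hence $\sum_iO(B_i)\le C\delta$. The means of $\nabla z$ over $B_i$ and $B_{i+1}$ differ by at most $CO(B_i)$, so \eqref{eq:chain1} follows. The first inequality in \eqref{eq:chain2} is then Poincar\'e's inequality, and the second follows by summation.
\end{proof}

\begin{corollary}\label{co:adm}
At an admissible point $x$ the limit $c(x)=\lim_{r\to0}z_{B_r(x)}$ exists and belongs to $\cC$. For $r\le r_0/4$,
\begin{equation}\label{eq:adm1}
\fint_{B_r(x)}\Big((1+r^2|\nabla u|^2)\,|z-c(x)|^2+r^2|\nabla z|^2\Big)\le Cr^{3/2}.
\end{equation}
On the set of all admissible points,
\begin{equation}\label{eq:adm2}
\sup|c-z_0|+\Lip(c-z_0)\le C\delta .
\end{equation}
\end{corollary}

\begin{proof}
If the centers of the chain $(B_i)$ converge to $x$, then $B_{r_i/2}(x)\subset B_i$. So both bounds in \eqref{eq:chain1} hold, with larger constants, on all balls $B_r(x)$ with $r\le r_0/2$. The first one, Poincar\'e's inequality and \eqref{eq:hardy} give the existence of $c(x)$ and \eqref{eq:adm1}. Admissibility gives $c(x)\in\cC$. The second bound and \eqref{eq:chain2} give
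\[
\fint_{B_r(x)}\big|z-z_0-(c-z_0)(x)\big|\le C\delta r,\qquad|(c-z_0)(x)|\le C\delta .
\]
Let $\tilde x$ be another admissible point and $s=|x-\tilde x|$. If $s\le r_0/4$, we use the first of these inequalities on $B_s(x)$ and on $B_{2s}(\tilde x)\supset B_s(x)$. Otherwise we use the second at both points. In either case $|(c-z_0)(x)-(c-z_0)(\tilde x)|\le C\delta s$.
\end{proof}

\subsection{Existence of singular points}

\begin{proposition}\label{pr:exist}
If $\delta$ is small, then for every $\kappa\in K$ there is $x\in U\cap\sing u$ such that $c(x)$ is a positive multiple of $(\kappa,1)$.
\end{proposition}

\begin{proof}
Put $\ell(z)=\bar z-z_*\kappa$. The kernel of this linear map is spanned by $(\kappa,1)$, and $\ell(z_0(x',y))=y-\kappa$.

\textsc{Step 1 (an admissible point in each slice).}
Fix $x'\in\R^3$ with $|x'|\le r_0$. We construct an admissible chain with centers $(x',y_i)$ and $\ell(z_{B_i})=0$. By \eqref{eq:close}, the continuous map $y\mapsto\ell(z_{B_{r_0}(x',y)})$ is within $C\delta$ of $y-\kappa$. By Brouwer's theorem it has a zero $y_0$ with $|y_0-\kappa|\le r_0/4$. The last coordinate of $z_{B_0}$ is within $C\delta$ of $1$, so $z_{B_0}\in\cC$.

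Suppose that $B_0,\dots,B_i$ have been chosen. By \eqref{eq:chain2},
\[
\big|\ell\big(z_{B_{r_{i+1}}(x',y)}\big)-(y-y_i)\big|\le C\delta r_i\qquad\text{for }|y-y_i|\le r_i/4 .
\]
Brouwer's theorem gives $y_{i+1}$. By the second inequality in \eqref{eq:chain2}, the last coordinate of $z_{B_{i+1}}$ is again within $C\delta$ of $1$, so $z_{B_{i+1}}\in\cC$. The constants do not depend on $i$. In the limit we get an admissible point $X(x')=(x',y(x'))\in U$ with $\ell(c(X(x')))=0$.

\textsc{Step 2 (degree).}
We have $y(x')-\kappa=-\ell\big((c-z_0)(X(x'))\big)$. For small $\delta$, \eqref{eq:adm2} shows that $X$ is Lipschitz on the ball $\{|x'|\le r_0\}$.

Suppose that the image of $X$ contains no singular point. Then $z\circ X=c\circ X$ takes values in $\cC$, where $G=0$. So $p\circ X$ is a continuous map of the ball into $\Sp^2$. By Proposition~\ref{pr:uniform} and \eqref{eq:close}, it is uniformly close to $x'/|x'|$ on the sphere $|x'|=r_0$ when $\delta$ is small. Thus it has degree one there, a contradiction.
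\end{proof}

\section{The spherical component}\label{s:p}

We now show that the singular set stays almost parallel to $\{0\}\times\R^{n-3}$ at all scales.

\begin{definition}
A $\gamma$-minimizer $u=(p,z)\colon B_1\to\n_\Lambda$ is \emph{$\eta$-round}, where $0<\eta\le1$, if $\|\gamma-\gamma_0\|_{C^3}\le\eta^2$ and for some $c\in\cC$
\[
\int_{B_1}(1+|\nabla u|^2)|z-c|^2+|\nabla z|^2\le\eta^2 .
\]
\end{definition}

For such a map, \eqref{eq:cacc} bounds $\nabla u$ locally in $L^q$. By \eqref{eq:G2},
\begin{equation}\label{eq:e}
\int_{B_1}e\le C\eta^2,\qquad\text{where }e=\big(G(z)+|\nabla G(z)|\big)(1+|\nabla u|^2).
\end{equation}
The equation for $p$ and the stationarity of $u$ give two approximate conservation laws. For every fixed test function $\zeta$ and test vector field $X$,
\begin{gather}
\int\sum_i(p\times\partial_ip)\,\partial_i\zeta=O(\eta^2),\label{eq:noether}\\
\int|\nabla p|^2\dv X-2\sum_{i,j}\partial_ip\cdot\partial_jp\;\partial_iX^j=O(\eta^2).\label{eq:stat}
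\end{gather}

A \emph{model} is a map $\Phi(x)=Q\Psi(R(x-a))$ with $Q\in SO(3)$, $R\in SO(n)$ and $a\in\R^n$. Its \emph{axis} is its singular set. Let $\xi_\Phi(x)$ be the vector from the nearest point of the axis to $x$, and let $\nabla_\Phi$ be the gradient in the directions of the axis. The \emph{excess} on a ball $B$ of radius $s$ is
\[
\cE(B,\Phi)=\fint_B|p-\Phi|^2+|\xi_\Phi\cdot\nabla p|^2+s^2|\nabla_\Phi p|^2 .
\]
It is scale invariant. For $\Phi=\Psi$ we have $\xi_\Phi=(x',0)$ and $\nabla_\Phi=\nabla_y$. The rotations $(p,z)\mapsto(Qp,z)$ preserve $\n$, so every model can be normalized to $\Psi$. We write
\[
\Sigma_\rho=\{x:|x|\le1-\rho,\ |\xi_\Phi(x)|\ge\rho\}.
\]

\begin{lemma}[Estimates away from the axis]\label{la:away}
Let $\rho\in(0,\frac18]$. If $u$ is $\eta$-round and $\cE(B_1,\Phi)+\eta$ is small enough in terms of $\rho$, then $u$ is smooth near $\Sigma_\rho$. On this set
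\[
|z-c|+|\nabla z|\le C_\rho\eta,\qquad\big|\Delta p+|\nabla p|^2p\big|\le C_\rho\eta^2,
\]
and $\|p-\Phi\|_{C^{1,1/2}(\Sigma_\rho)}\le C_\rho\big(\|p-\Phi\|_{L^2(\Sigma_{\rho/2})}+\eta\big)$.
\end{lemma}

\begin{proof}
Consider balls centered in $\Sigma_{\rho/2}$ whose radius is a small multiple of $\rho$. On them $u$ has small mean oscillation, so Proposition~\ref{pr:uniform} bounds its first two derivatives. Then $|\Delta_\gamma(z-c)|\le C_\rho|z-c|$ by \eqref{eq:G2}, which gives the first estimate. The second follows from \eqref{eq:EL} and \eqref{eq:G2}. Subtracting the equation of $\Phi$, we get
\[
|\Delta(p-\Phi)|\le C_\rho\big(|p-\Phi|+|\nabla(p-\Phi)|+\eta^2\big)
\]
on a slightly larger set than $\Sigma_\rho$. Linear interior estimates finish the proof.
\end{proof}

\subsection{An inequality on three-dimensional slices}
Let $A=\nabla'p$, a $3\times3$ matrix with $Av=(v\cdot\nabla')p$. On almost every slice $y=\mathrm{const}$ we have, in the sense of distributions,
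\[
N(A):=(\tr A)^2-\tr(A^2)=\dv'Y,\qquad Y=(\tr A)\,p-Ap .
\]
Lin \cite{Lin} observed that $|A|^2\ge N(A)$ for maps into $\Sp^2$. We keep a remainder term. If $|p|=1$ and $p^TA=0$, take $p$ as the third basis vector. Then the last row of $A$ vanishes, its last column is $Ap$, and $N(A)$ is twice the determinant of the upper left $2\times2$ block. Hence
\begin{equation}\label{eq:lin}
|A|^2-N(A)\ge|Ap|^2 .
\end{equation}

For maps into $\n$ we have instead $|p|^2=1-G$ and $|p^TA|\le|\nabla G||\nabla u|$. Where $G\le\frac12$ we apply \eqref{eq:lin} to $\hat p=p/|p|$ and $(I-\hat p\hat p^T)A$. Where $G>\frac12$ we have $|A|^2\le2e$. So for a suitable constant $C_1$,
\begin{equation}\label{eq:D}
\mathcal D:=|A|^2-N(A)+C_1e\ge|Ap|^2 .
\end{equation}
The next lemma shows that $\mathcal D$ controls the radial derivative of $p$, without any information on the singular set.

\begin{lemma}\label{la:slice}
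Let $0<\rho\le1$. For almost every slice $S=\{|x'|<\rho\}\times\{y\}$ such that $u$ is smooth near $\partial S$ and $|p-\Psi|+|\nabla(p-\Psi)|\le b\le1$ on $\partial S$, we have
\[
\int_S|x'\cdot\nabla'p|^2+|p-\Psi|^2\le C\rho^2\int_S\mathcal D+C_\rho\Big(b^2+\int_Se\Big),
\]
where $C$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
Put $\sigma=x'/\rho$ and $m=\sigma\times p$. Then $|m|\le1$ in $S$ and $|m|\le b$ on $\partial S$. Moreover,
\[
(p\cdot\nabla')m=\sigma\times Ap,\qquad|\nabla'm|\le C(\rho^{-1}+|A|).
\]
Set
\[
I=\int_S|m|^2(\rho^{-2}+|A|^2),\qquad J=\int_S\mathcal D+C_\rho\Big(b^2+\int_Se\Big),
\]
with $C_\rho$ large. The formulas for $m$ give $\big|Y\cdot\nabla'|m|^2\big|\le C|m||Ap|(\rho^{-1}+|A|)$. We multiply the inequality $|A|^2\le\mathcal D+\dv'Y$ by $|m|^2$ and integrate by parts. By \eqref{eq:D},
\begin{equation}\label{eq:I1}
\int_S|m|^2|A|^2\le CJ+C\sqrt{IJ}.
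\end{equation}
Next,
\[
\dv'\big(|m|^2(\sigma\cdot p)\,p\big)=|m|^2\Big(\frac{1-G}\rho+\sigma\cdot Ap+(\sigma\cdot p)\tr A\Big)+2(\sigma\cdot p)\,m\cdot(\sigma\times Ap).
\]
Integrating, dividing by $\rho$ and using Young's inequality, we find
\[
\rho^{-2}\int_S|m|^2\le C\int_S|m|^2|A|^2+CJ .
\]
Together with \eqref{eq:I1} this gives $I\le CJ$.

The identity $\sigma=(\sigma\cdot p)p+p\times m+G\sigma$ shows that $|A\sigma|\le|Ap|+|m||A|+G|A|$. Hence $\int_S|Ax'|^2\le C\rho^2J$. Finally, let $v=p-\Psi$. Then $x'\cdot\nabla'v=Ax'$, and integration of $\dv'(|v|^2x')$ gives $\int_S|v|^2\le C\int_S|Ax'|^2+C_\rho b^2$.
\end{proof}

\subsection{The excess does not concentrate on the axis}

\begin{proposition}\label{pr:reverse}
There are $\rho\in(0,\frac18]$ and $C$ such that, if $u$ is $\eta$-round and $\cE(B_1,\Psi)+\eta$ is small enough, then
\[
\cE(B_{1/4},\Psi)\le\frac1{32}\,\cE(B_1,\Psi)+C\int_{\Sigma_{\rho/2}}|p-\Psi|^2+C\eta^2 .
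\]
\end{proposition}

\begin{proof}
The number $\rho$ is chosen at the end. Put $b=\|p-\Psi\|_{C^1(\Sigma_\rho)}+\eta$. By Lemma~\ref{la:away}, it is enough to prove the inequality with $C_\rho b^2$ in place of the last two terms. The region $|x'|\ge\rho$ contributes at most $Cb^2$ to the left-hand side.

Let $\zeta(y)$ be a cutoff function, equal to $1$ for $|y|\le\frac14$ and supported in $|y|<\frac12$. Let $T=\{|x'|<\rho\}$, $r=|x'|$ and $\omega=x'/r$. We use the stationarity of $u$ in $T$ with the vector field $\zeta^2\,(x',0)$. This is allowed since $u$ is smooth near $\partial T\cap\operatorname{supp}\zeta$. As in \eqref{eq:stat}, the contributions of $z$ and of $\gamma-\gamma_0$ are $O(\eta^2)$, and on $\partial T$ this follows from Lemma~\ref{la:away}. The result is
\begin{multline}\label{eq:poh}
\int_T\zeta^2\big(|A|^2+3|\nabla_yp|^2\big)\le\rho\int_{\partial T}\zeta^2\big(|\nabla p|^2-2|\partial_rp|^2\big)\\
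+4\int_T\zeta\,(x'\cdot\nabla'p)\cdot(\nabla\zeta\cdot\nabla_yp)+C_\rho\eta^2 .
\end{multline}
Fix a slice $S$ of $T$ and write $p=\omega+v$ on $\partial S$. Integration by parts on $\partial S$ gives
\[
\rho\int_{\partial S}\big(|\nabla p|^2-2|\partial_rp|^2\big)=8\pi\rho+\frac4\rho\int_{\partial S}\omega\cdot v+O_\rho(b^2).
\]
The integral $\int_SN(A)$ depends only on the trace of $p$. We compute it with the extension $x'/\rho+\tilde v$, where $\tilde v$ extends $v$ and $\|\tilde v\|_{C^1}\le C_\rho b$:
\[
\int_SN(A)=\int_S\Big(\frac6{\rho^2}+\frac4\rho\dv'\tilde v+N(\nabla'\tilde v)\Big)=8\pi\rho+\frac4\rho\int_{\partial S}\omega\cdot v+O_\rho(b^2).
\]
The constant and the linear terms agree. Subtracting $\int_T\zeta^2N(A)$ from \eqref{eq:poh} and using \eqref{eq:e}, we get
\[
\int_T\zeta^2\big(\mathcal D+|\nabla_yp|^2\big)\le C_\rho b^2+C\Big(\int_T\zeta^2|x'\cdot\nabla'p|^2\Big)^{1/2}\cE(B_1,\Psi)^{1/2}.
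\]
By Lemma~\ref{la:slice} and Young's inequality, the last term is at most
\[
\frac12\int_T\zeta^2\mathcal D+C\rho^2\cE(B_1,\Psi)+C_\rho b^2 .
\]
We absorb the first summand and apply Lemma~\ref{la:slice} once more:
\[
\int_T\zeta^2\big(|p-\Psi|^2+|x'\cdot\nabla'p|^2+|\nabla_yp|^2\big)\le C\rho^2\cE(B_1,\Psi)+C_\rho b^2 .
\]
Here $C$ is independent of $\rho$, so a small $\rho$ gives the claim.
\end{proof}

\subsection{Decay of the excess}

\begin{proposition}\label{pr:decay}
There are $\vartheta\in(0,1)$, $\eps_2>0$ and $C$ with the following property. Suppose that $u$ is $\eta$-round, that $0\in\sing u$, and that
\[
\tau^2:=\cE(B_1,\Phi)+\eta\le\eps_2
\]
for some model $\Phi$. Then there is a model $\Phi'$, whose rotations $Q,R$ differ from those of $\Phi$ by at most $C\tau$, such that $\cE(B_\vartheta,\Phi')\le\frac14\tau^2$.
\end{proposition}

\begin{proof}
Take any sequence $u_i$, $\Phi_i$, $\eta_i$ as in the statement with $\tau_i\to0$. The metrics and the parameters $\Lambda$ may vary with $i$. It suffices to prove the conclusion along a subsequence, with $\vartheta$ and $C$ independent of the sequence.

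By Lemma~\ref{la:away}, the distance from the singular point to the axis of $\Phi_i$ tends to zero. After rigid motions we may assume that $\Phi_i=\Psi$, and that $u_i$ is defined on $B_1(a_i)$ and singular at $a_i$, where $a_i\to0$. We keep the notation $r=|x'|$, $\omega=x'/r$.

\textsc{Step 1 (blow-up).}
Let $w_i=(p_i-\Psi)/\tau_i$, and note that $\eta_i/\tau_i\to0$. Along a subsequence, $w_i\to w$ in $C^1_{loc}$ away from the axis. Also $w_i\rightharpoonup w$ and $\nabla_yw_i\rightharpoonup\nabla_yw$ in $L^2_{loc}(B_1)$, and $\|w\|_{L^2(B_1)}\le C$. By the $L^q$ bound, $\nabla p_i\to\nabla\Psi$ strongly in $L^2_{loc}(B_1)$.

By Lemma~\ref{la:away}, we have $w\cdot\omega=0$, and away from the axis $w$ solves the Jacobi equation
\begin{equation}\label{eq:jacobi}
\partial_r^2w+\frac2r\partial_rw+\Delta_yw-\frac1{r^2}\mathcal Lw=0 .
\end{equation}
Here $\mathcal L$ is the Jacobi operator of the identity of $\Sp^2$, that is, the nonnegative Hodge Laplacian on vector fields minus $2$. Its eigenvalues are $l(l+1)-2$ for $l\ge1$. Its kernel consists of the fields $a^\top+b\times\omega$, where $a,b\in\R^3$ and $a^\top=a-(a\cdot\omega)\omega$. Accordingly we write
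\[
w=\frac{\phi(r,y)^\top}r+\psi(r,y)\times\omega+w^\perp,\qquad
\phi=\frac{3r}{8\pi}\int_{\Sp^2}w\,d\omega,\quad\psi=\frac3{8\pi}\int_{\Sp^2}\omega\times w\,d\omega .
\]
Then $\phi$ is bounded in $L^2(dr\,dy)$ and $\psi$ in $L^2(r^2dr\,dy)$.

\textsc{Step 2 (the conditions on the axis).}
Let $\zeta(r,y)$ be a test function which is independent of $r$ for small $r$. Dividing \eqref{eq:noether} by $\tau_i$ and passing to the limit, we get
\begin{equation}\label{eq:psi}
\iint(\partial_r\psi\,\partial_r\zeta+\nabla_y\psi\cdot\nabla_y\zeta)\,r^2\,dr\,dy=0 .
\end{equation}
Next take $X=\zeta\,(v,0)$ in \eqref{eq:stat}, with $v\in\R^3$:
\[
\int|\nabla p_i|^2(\omega\cdot v)\,\partial_r\zeta-2\,\partial_vp_i\cdot\big(\partial_rp_i\,\partial_r\zeta+\nabla_yp_i\cdot\nabla_y\zeta\big)=O(\eta_i^2).
\]
On the support of $\partial_r\zeta$ the convergence is in $C^1$, and there
\[
\frac1{\tau_i}\int_{\Sp^2}|\nabla p_i|^2\,\omega\cdot v\,d\omega\to\frac2{r^2}\int_{\Sp^2}(\dv_{\Sp^2}w)\,\omega\cdot v\,d\omega=-\frac2{r^2}\int_{\Sp^2}w\cdot v\,d\omega .
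\]
In the other terms $\partial_vp_i\to v^\top/r$ strongly in $L^2_{loc}$. With $W=\int_{\Sp^2}w\,d\omega$ the limit identity is
\[
\iint\big((W+r\,\partial_rW)\,\partial_r\zeta+r\,\nabla_yW\cdot\nabla_y\zeta\big)\,dr\,dy=0,
\]
that is,
\begin{equation}\label{eq:phi}
\iint(\partial_r\phi\,\partial_r\zeta+\nabla_y\phi\cdot\nabla_y\zeta)\,dr\,dy=0 .
\end{equation}

In \eqref{eq:psi} and \eqref{eq:phi} we may move all derivatives onto $\zeta$. Every smooth test function which is even in $r$ is a limit of test functions of the above kind, with bounded second derivatives converging for $r>0$. To see this, cut off $\zeta(r,y)-\zeta(0,y)=O(r^2)$ near $r=0$. By Weyl's lemma, $\psi(|x'|,y)$ is harmonic in the unit ball of $\R^n$, and the even extension of $\phi$ is harmonic in the unit ball of $\R\times\R^{n-3}$.

\textsc{Step 3 (decay of the limit).}
Let $h(r,y)$ be the norm of $w^\perp$ in $L^2(\Sp^2)$. Since $\mathcal L\ge4$ on the complement of its kernel, \eqref{eq:jacobi} gives
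\[
\partial_r^2h+\frac2r\partial_rh+\Delta_yh\ge\frac{4h}{r^2}
\]
weakly for $r>0$. Regard $r$ as the radial variable of $\R^5$. Then the function $k=h/r$ is subharmonic in the unit ball of $\R^5\times\R^{n-3}$, away from $\{r=0\}$. Moreover,
\[
\iint r^{-2}k\;r^4\,dr\,dy=\iint h\,r\,dr\,dy\le C .
\]
So the error made by cutting off a test function near $r=0$ tends to zero, and $k$ is subharmonic in the whole ball. Thus $h\le Cr$ in $B_{1/2}$.

Put
\[
w_*=\frac{(\phi(0)+\nabla_y\phi(0)y)^\top}r+\psi(0)\times\omega .
\]
Its coefficients are bounded by $C$. Taylor's formula for $\phi$ and $\psi$, and the bound for $h$, give
\begin{equation}\label{eq:lindecay}
\fint_{B_s}|w-w_*|^2\le C\fint_{B_s}\Big(\frac{|x|^4}{r^2}+|x|^2\Big)\le Cs^2\qquad\text{for }s\le\tfrac14 .
\end{equation}

\textsc{Step 4 (the new model).}
The field $w_*$ is the derivative at $t=0$ of a smooth family of models $\Phi^t$ with $\Phi^0=\Psi$. Its three terms come from a translation, a tilt of the axis, and a rotation of the target. Let $\Phi_i'=\Phi^{\tau_i}$, and choose points $b_i\to0$ on its axis. Put
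\[
E(s)=\limsup_{i\to\infty}\tau_i^{-2}\,\cE(B_s(b_i),\Phi_i').
\]
Since $\nabla\Psi$ and $\nabla p_i$ are locally bounded in $L^2$, we have $E(\frac14)\le C$. Away from the axis, $(p_i-\Phi_i')/\tau_i\to w-w_*$ locally uniformly.

For fixed $s\le\frac14$, the rescaling of $u_i$ on $B_s(b_i)$ is $C_s\eta_i$-round, and its excess tends to zero. Proposition~\ref{pr:reverse} and \eqref{eq:lindecay} therefore give
\[
E(s/4)\le\tfrac1{32}E(s)+Cs^2 .
\]
It follows that $E(s)\le Cs^2$ for $s=4^{-l}$, $l\ge1$. Fix such an $s$ with $2^nCs^2<\frac14$, and put $\vartheta=s/2$. For large $i$ we have $B_\vartheta(a_i)\subset B_s(b_i)$, and so $\cE(B_\vartheta(a_i),\Phi_i')\le\frac14\tau_i^2$.
\end{proof}

\begin{corollary}\label{co:graph}
For every $\eps>0$ there is $\delta>0$ such that, under assumption \eqref{eq:close},
\[
|x'|\le\eps\quad\text{and}\quad|x'-\tilde x'|\le\eps|x-\tilde x|\qquad\text{for all }x,\tilde x\in U\cap\sing u .
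\]
At each such point $x$ the tangent map is unique. In $\gamma(x)$-orthonormal coordinates it is $(\Phi,c(x))$, where $\Phi$ is a model whose axis passes through the origin.
\end{corollary}

\begin{proof}
By Proposition~\ref{pr:uniform}, the supremum of $|x'|$ over $U\cap\sing u$ tends to zero with $\delta$. This gives the first inequality. It also gives the second one for pairs of points whose distance exceeds any fixed positive number.

Fix $x\in U\cap\sing u$ and a small $\sigma>0$. Put $s_i=\vartheta^i\sigma$ and
\[
u^i(\xi)=u\big(x+s_i\,\gamma(x)^{-1/2}\xi\big),\qquad\xi\in B_1 .
\]
By \eqref{eq:adm1}, the map $u^i$ with its rescaled metric is $\eta_i$-round, where $\eta_i=Cs_i^{1/2}$. For fixed $\sigma$, the excess of $u^0$ with respect to $\Phi_0=\Psi(\cdot+x/\sigma)$ tends to zero with $\delta$, uniformly in $x$.

Proposition~\ref{pr:decay} produces successive models $\Phi_i$ for the maps $u^i$. The corresponding numbers $\tau_i$ satisfy $\tau_{i+1}\le\frac12\tau_i+\eta_{i+1}^{1/2}$, and therefore
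\[
\sum_i\tau_i\le2\tau_0+C\sigma^{1/4}.
\]
Choosing first $\sigma$ and then $\delta$, we make this sum as small as we like. In particular, the iteration never stops. The rotations of the models converge, and all their axes make a small angle with $\{0\}\times\R^{n-3}$.

Let $\tilde x\neq x$ be a singular point with $|x-\tilde x|\le\sigma/4$. For some $i$ it corresponds to a singular point $\xi$ of $u^i$ with $\vartheta/2\le|\xi|\le\frac12$. By Lemma~\ref{la:away}, both $0$ and $\xi$ are as close as we like to the axis of $\Phi_i$. This proves the second inequality.

Finally, $\tau_i\to0$, so the distance from $0$ to the axis of $\Phi_i$ tends to zero. Hence $u^i$ converges to a map of the stated form. This limit is homogeneous and the ratios $s_{i+1}/s_i$ are constant, so it is the only tangent map.
\end{proof}

\section{Persistence of the singular set}

\subsection{Local case}
We first identify the singular set of any minimizer which is close to $u_0$. No assumption on its trace is needed.

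\begin{theorem}\label{th:local}
Let $\Omega\subset\R^n$ be a bounded open set, let $U$ be open with $K\subset U\Subset\Omega$, and let $\eps\in(0,1)$. There is $\delta>0$ such that every $\gamma$-minimizer $u\colon\Omega\to\n_\Lambda$ satisfying \eqref{eq:close} has
\[
U\cap\sing u=H(K),
\]
where $H$ is a bi-Lipschitz homeomorphism of $\R^n$, equal to the identity outside $U$, with $\sup|H-\id|+\Lip(H-\id)\le\eps$.
\end{theorem}

\begin{proof}
Let $Z=U\cap\sing u$. By Proposition~\ref{pr:back} and Corollary~\ref{co:adm}, the map $c=(\bar c,c_*)$ is defined on $Z$ and takes values in $\cC$, with $|c_*-1|\le C\delta$. Hence
\[
k(x)=\bar c(x)/c_*(x)
\]
defines a map $k\colon Z\to K$. It is onto by Proposition~\ref{pr:exist}. Since
\[
k(x)-y=\frac{(\bar c(x)-y)-(c_*(x)-1)\,y}{c_*(x)},
\]
estimate \eqref{eq:adm2} bounds the supremum and the Lipschitz constant of $k(x)-y$ on $Z$ by $C\delta$.

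Let $T(x)=(0,k(x))$. By Corollary~\ref{co:graph}, the quantity $\sup|T-\id|+\Lip(T-\id)$ tends to zero with $\delta$. So $T$ is a bijection of $Z$ onto $K$, and $T^{-1}-\id$ is small in the same sense. We extend $T^{-1}-\id$ to $\R^n$ as a small Lipschitz map, and multiply it by a fixed cutoff function which is supported in $U$ and equals $1$ on $K$. Adding the identity gives $H$. It is a bi-Lipschitz homeomorphism because $\Lip(H-\id)<1$.
\end{proof}

\subsection{Global case}
It remains to find a smooth boundary map whose minimizers are close to $u_0$ and have no singular points outside $U$. We obtain it by restricting a minimizer on a larger domain.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Choose open sets $K\subset U\Subset\Omega\Subset U'\Subset B$, where $B$ is a ball centered at the origin. Let $\delta$ be small enough for two applications of Theorem~\ref{th:local}. The first is to the pair $U\Subset\Omega$ with the given $\eps$. The second is to the pair $U'\Subset B$, with a tolerance smaller than $\dist(K,\partial U)$.

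\textsc{Step 1 (minimizers on the large ball).}
For large $\Lambda$ the map
\[
v_\Lambda=\big(\sqrt{1-G(z_0)}\,\Psi,\ z_0\big)
\]
belongs to $W^{1,2}(B,\n_\Lambda)$, and $v_\Lambda\to u_0$ in $W^{1,2}(B)$ as $\Lambda\to\infty$. Let $u_\Lambda\colon B\to\n_\Lambda$ be any $\gamma_0$-minimizer with the trace of $v_\Lambda$. We claim that $u_\Lambda\to u_0$ in $W^{1,2}(B)$.

These maps are bounded in $W^{1,2}$. Let $(p,z)$ be a weak and almost everywhere limit of a subsequence. It has the trace of $u_0$ and at most the energy of $u_0$. Also $|p|=1$, because $G\to0$ locally uniformly. Each slice $y=\mathrm{const}$ of $B$ is a ball centered on the axis. By \eqref{eq:lin}, on almost every slice
\[
\int|\nabla'p|^2\ge\int N(\nabla'p)=\int N(\nabla'\Psi)=\int|\nabla'\Psi|^2 .
\]
Since $z_0$ is harmonic, the energy bound forces $z=z_0$ and $\nabla_yp=0$. The trace then gives $p=\Psi$. The energies converge, so the convergence is strong.

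We fix $\Lambda\ge4/\delta$ such that every choice of $u_\Lambda$ is within $\delta/4$ of $u_0$ in $W^{1,2}(B)$, and we put $\n=\n_\Lambda$. By Theorem~\ref{th:local}, every such $u_\Lambda$ is smooth in a neighborhood of $\overline\Omega\setminus U$.

\textsc{Step 2 (the boundary map).}
Fix one $u_\Lambda$ and let $\vp_*$ be its restriction to $\partial\Omega$. This is a smooth map. Let $u$ be any $\gamma_0$-minimizer on $\Omega$ with trace $\vp_*$. Extended by $u_\Lambda$, it becomes a minimizer on $B$ with the trace of $v_\Lambda$. By Step 1, $u$ is within $\delta/4$ of $u_0$ and is smooth near $\overline\Omega\setminus U$.

\textsc{Step 3 (perturbation).}
Suppose that no $\delta_*$ has the required property. Then there are $\vp_i\to\vp_*$ and $\gamma_i\to\gamma_0$ in $C^3$, and $\gamma_i$-minimizers $u_i$ with traces $\vp_i$, for which the conclusion fails.

Extend $\vp_i-\vp_*$ to maps $\phi_i\to0$ in $C^1(\overline\Omega)$, and let $\Pi$ be the nearest point projection onto $\n$. Comparison with $\Pi(u_\Lambda+\phi_i)$ shows that the upper limit of the energies of $u_i$ is at most the least energy for $\vp_*$. Hence a subsequence converges strongly in $W^{1,2}(\Omega)$ to a minimizer $u$ with trace $\vp_*$.

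By Step 2, $u$ has small scaled energy on all balls of some small fixed radius centered in $\overline\Omega\setminus U$. For large $i$ so does $u_i$. The interior and boundary small energy regularity theorems \cite{SU1,SU2} give $\sing u_i\subset U$. Moreover, $u_i$ satisfies \eqref{eq:close} for large $i$. By Theorem~\ref{th:local}, $\sing u_i=H_i(K)$ with $H_i$ as required. This contradiction ends the proof.
\end{proof}

\end{document}
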